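\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\cl}[1]{{\mathcal #1}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\ep}{\varepsilon}
\newcommand{\HH}{{\rm H}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\title[Counting Rational Points Without Descent]{Counting Rational Points on Curves of Positive Genus Without Descent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a plane curve of degree $d$ and positive genus has at most
$(d\log B)^A B^{2/d-2/(2d^3+d)}$ rational points of height at most $B$, with $A$ an absolute
constant. The saving over the exponent $2/d$ is thus of order $d^{-3}$, whereas descent yields in
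general a saving which is exponentially small in the genus. The proof uses neither the
Mordell--Weil group nor class groups. We lift the rational points to integral points on an
additive torsor over the curve, and apply the determinant method to that surface.
\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

Let $F\in\Z[x_0,x_1,x_2]$ be a primitive, absolutely irreducible form of degree $d$, and let
$\|F\|$ be the largest modulus of its coefficients. We assume throughout that the plane curve $C$
given by $F=0$ has positive geometric genus. It may be singular, but necessarily $d\ge3$. Our
problem is to estimate
\[
N(B)=\#\{P\in C(\Q):\,H(P)\le B\}
\]
independently of the coefficients of $F$. Here $B\ge3$, and $H(P)$ is the largest modulus of the
coordinates of a primitive integer vector representing $P$.

The determinant method of Bombieri and Pila~\cite{BP}, in the $p$-adic form due to
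Heath-Brown~\cite{ann}, shows that $N(B)\ll_{d,\ep}B^{2/d+\ep}$. Walsh~\cite{Wa} removed the $\ep$.
Castryck, Cluckers, Dittmann and Nguyen~\cite{CCDN} obtained $N(B)\ll d^4B^{2/d}$, and Binyamini,
Cluckers and Novikov~\cite{BCN} obtained $N(B)\ll d^2B^{2/d}(\log B)^{\kappa}$, with absolute
constants. None of these results takes account of the genus, and for rational curves the exponent
$2/d$ cannot be lowered.

In positive genus one expects $O_{d,\ep}(B^\ep)$ points. Ellenberg and Venkatesh~\cite{EV} proved
that
\begin{equation}\label{ev}
N(B)\ll_d B^{2/d-\delta(d)}
\end{equation}
for some $\delta(d)>0$. For smooth cubics Heath-Brown and Testa~\cite{HBT} showed that any
$\delta<1/110$ is admissible. They deduced this from a bound in terms of the rank, which was later
sharpened by Tran~\cite{Tr}. These arguments, like the sphere-packing method of Helfgott and
Venkatesh~\cite{HV}, need an estimate for the rank of the Jacobian or for a set of twists. Such
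estimates come from class groups of fields generated by torsion points. The degrees of these fields
are in general exponential in the genus, so that the resulting $\delta(d)$ is exponentially small
in $d^2$.

We shall exploit the genus in a different way, through the group $\HH^1(C,\cl{O}_C)$. This gives a
saving of polynomial size in every degree.

\begin{theorem}\label{one}
There is an absolute constant $A$ such that
\[
N(B)\le (d\log B)^A\,B^{\,2/d-2/(2d^3+d)}
\]
for every plane curve of degree $d$ and positive geometric genus, and every $B\ge3$.
\end{theorem}

The exponent is $4d/(2d^2+1)$, which takes the values $12/19$, $16/33$ and $20/51$ for $d=3,4,5$.
For cubics the saving is $2/57$, against $1/110$ in~\cite{HBT}. In that case $2$-descent involves
only a cubic field, and one should be able to do better by combining~\cite{HV} with the rank bound
of~\cite{six}. The interest of Theorem~\ref{one} lies in general $d$. As far as we know, no saving
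of size $d^{-O(1)}$ has been established before, even with a constant depending arbitrarily on $d$.

When the coefficients are small the method gives much more.

\begin{theorem}\label{two}
There is an absolute constant $A$ such that, under the same hypotheses,
\[
N(B)\le L^A\exp\Bigl(3\sqrt{d^{-1}\log B\,\log(L^A\|F\|)}\,\Bigr),\qquad L=d\log B.
\]
\end{theorem}

\begin{corollary}
If $\kappa\ge0$ and $\|F\|\le B^{\kappa/d}$ then
$N(B)\ll_{d,\ep}B^{3\sqrt\kappa/d+\ep}$ for every $\ep>0$.
\end{corollary}

We do not reach the expected bound $O_{d,\ep}(B^\ep)$. We should also mention that a proof of
Vojta's conjecture was announced in December 2026~\cite{Al}; see~\cite{As} for related
announcements. By the work of Caporaso, Harris and Mazur~\cite{CHM}, that conjecture implies
$N(B)\ll_d1$ in genus at least two, which for fixed $d$ is far stronger than Theorem~\ref{one}. We
have not seen the announced proofs, and make no use of them. Our argument is elementary, and is
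uniform in $d$ as well as in the coefficients.

The idea is as follows. Each rational point of $C$ lifts to about $\|F\|$ integral points of small
size on a torsor over $C$ under the additive group. On this surface there are integer-valued
functions of degree $j$ along the fibres whose size is roughly $B^d\|F\|^j$. Thus the new variable
costs powers of $\|F\|$ only, and not powers of $B$. When $\|F\|<B^{1/d}$, roughly, the determinant
method is therefore more efficient on the surface than on $C$. The genus is needed to control the
auxiliary curves which it produces. For larger $\|F\|$ we use the factor $\|F\|^{-1/d^2}$ found by
Ellenberg and Venkatesh~\cite{EV}, and independently by Heath-Brown, which we re-derive with the
uniformity we need.

Several ingredients are familiar from other settings. The torsor comes from the universal vector
extension of the Jacobian, whose functions are a standard tool in transcendence theory. The
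generating series in \S\ref{BA} is a formal Baker--Akhiezer function, as in Krichever~\cite{Kr}.
The comparison of auxiliary curves along a chain of moduli in \S\ref{moduli} is an idea of
Salberger~\cite{Sa}.

From now on all implied constants are absolute, and $L=d\log B$. Since $L>3$, absolute constants
can be absorbed into factors $L^{O(1)}$.

\section{The Lifting Argument}\label{lifting}

For a Laurent polynomial $G$ we write $|G|_1$ for the sum of the moduli of its coefficients, and we
put
\[
M=|F|_1,\qquad h=\log M.
\]
The index $i$ will be read modulo $3$. We set
\[
R_i=\Z[x_0,x_1,x_2,x_i^{-1}],\qquad R_{i,i+1}=\Z[x_0,x_1,x_2,x_i^{-1},x_{i+1}^{-1}].
\]

Let $e_0,e_1,e_2$ be positive integers with sum $d$, and let $u_i=x_i^{e_i}$. Every monomial of
degree $d$ is divisible by some $u_i$. Assigning each term of $F$ to one such index, we obtain
\begin{equation}\label{split}
F=u_0A_0+u_1A_1+u_2A_2,\qquad |A_0|_1+|A_1|_1+|A_2|_1=M,
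\end{equation}
with integer forms $A_i$. The functions
\[
g_i=\frac{A_{i+2}}{u_iu_{i+1}}\in R_{i,i+1}
\]
are homogeneous of degree zero, and
\begin{equation}\label{gamma}
g_0+g_1+g_2=\frac{F}{u_0u_1u_2}.
\end{equation}
They therefore form a \v{C}ech cocycle for the cover of $C$ by the sets
$C_i=C\cap\{x_i\ne0\}$. Let $\widetilde C$ be the normalization of $C$ over $\overline\Q$.

\begin{lemma}\label{class}
One can choose $e_0,e_1,e_2$ so that $(g_0,g_1,g_2)$ has non-zero class in
$\HH^1(\widetilde C,\cl{O}_{\widetilde C})$.
\end{lemma}

\begin{proof}
The sequence $0\to\cl{O}_{\Proj^2}(-d)\to\cl{O}_{\Proj^2}\to\cl{O}_C\to0$ gives an isomorphism from
$\HH^1(C,\cl{O}_C)$ to $\HH^2(\Proj^2,\cl{O}(-d))$. By~(\ref{gamma}) it sends our cocycle to the
class of $x_0^{-e_0}x_1^{-e_1}x_2^{-e_2}$. As the $e_i$ vary these classes form a basis, see the
proof of~\cite[Theorem~III.5.1]{Ha}. The quotient of the direct image of $\cl{O}_{\widetilde C}$ by
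$\cl{O}_C$ has finite support, so $\HH^1(C,\cl{O}_C)$ maps onto
$\HH^1(\widetilde C,\cl{O}_{\widetilde C})$. The latter space is non-zero because the genus is
positive.
\end{proof}

We fix such a choice. The torsor mentioned in the introduction is obtained by gluing the surfaces
$C_i\times\mathbb{A}^1$, with fibre coordinates $\zeta_i$, by the rule $\zeta_{i+1}=\zeta_i+g_i$.
The next lemma, which will be proved in \S\ref{BA}, supplies sections of $\cl{O}(d)$ on it.

\begin{lemma}\label{sections}
Let $\nu\in\{0,1,2\}$. For each $i$ and each $l\ge0$ there is an element
$\varphi^{(i)}_{\nu,l}\in R_i$, homogeneous of degree $d$, such that the following hold.
\begin{enumerate}
\item[(i)] We have $\varphi^{(i)}_{\nu,0}=x_\nu^d$.
\item[(ii)] The product $x_i^{dl}\varphi^{(i)}_{\nu,l}$ is a polynomial, and
$|\varphi^{(i)}_{\nu,l}|_1\le l!\,(13M)^l$.
\item[(iii)] For every $j\ge0$ the polynomials
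\[
S^{(i)}_{\nu,j}(\x,Z)=\sum_{l=0}^j\binom jl\varphi^{(i)}_{\nu,l}(\x)Z^{j-l}
\]
satisfy $S^{(i)}_{\nu,j}(\x,Z)-S^{(i+1)}_{\nu,j}(\x,Z+g_i)\in F\cdot R_{i,i+1}[Z]$.
\end{enumerate}
\end{lemma}

We shall work in the chart $i=0$. Put $f(\xi_1,\xi_2)=F(1,\xi_1,\xi_2)$, let
\[
Y=\{(\xi_1,\xi_2,\zeta)\in\mathbb{A}^3:\,f(\xi_1,\xi_2)=0\},
\]
and define
\[
s_{\nu,j}(\xi_1,\xi_2,\zeta)=S^{(0)}_{\nu,j}(1,\xi_1,\xi_2,\zeta).
\]
This is an integer polynomial of degree at most $d(j+1)$. Moreover $s_{0,j}$ is monic of degree $j$
in $\zeta$. The other two charts are needed only for the next two lemmas.

\begin{lemma}\label{lift}
Let $\x$ be a primitive integer zero of $F$ with $x_0>0$ and $\max|x_i|\le B$. Then there are $M$
distinct points $\ba=(x_1/x_0,x_2/x_0,z_0/x_0^{e_0})$ of $Y$, with $z_0\in\Z$ and
$|z_0|\le2MB^d$, such that
\[
x_0^ds_{\nu,j}(\ba)\in\Z\qquad\mbox{and}\qquad|x_0^ds_{\nu,j}(\ba)|\le2B^d\,j!\,(13M)^j
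\]
for all $\nu$ and $j$.
\end{lemma}

\begin{proof}
Evaluate $\mathbf u=(u_0,u_1,u_2)$ and $\mathbf A=(A_0,A_1,A_2)$ at $\x$. Then $\mathbf u$ is
primitive, and $\mathbf u\cdot\mathbf A=0$ by~(\ref{split}). Take $\mathbf v\in\Z^3$ with
$\mathbf u\cdot\mathbf v=1$. For every $t\in\Z$ the integer vector
$\mathbf z=\mathbf A\times\mathbf v+t\mathbf u$ satisfies $\mathbf u\times\mathbf z=\mathbf A$, that
is to say,
\begin{equation}\label{cross}
u_iz_{i+1}-u_{i+1}z_i=A_{i+2}.
\end{equation}
Put $\zeta_i=z_i/u_i$ whenever $x_i\ne0$. Choose an index $I$ for which $|x_I|$ is maximal, and
retain the $M$ values of $t$ for which $0\le\zeta_I<M$. The bound for $z_0$ is then clear if $I=0$,
and follows from~(\ref{cross}) otherwise.

By~(\ref{cross}) we have $\zeta_{i+1}=\zeta_i+g_i(\x)$ when $x_ix_{i+1}\ne0$. Any two distinct
indices are consecutive modulo $3$, so Lemma~\ref{sections}(iii) shows that
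\[
x_0^ds_{\nu,j}(\ba)=S^{(i)}_{\nu,j}(\x,\zeta_i)\qquad\mbox{whenever }x_i\ne0.
\]
Given a prime $p$ we may take $i$ with $p\nmid x_i$, and we see that this number is $p$-integral.
It is therefore an integer. Taking $i=I$ instead, we find that its modulus is at most
\[
B^d\sum_{l=0}^j\binom jl\,l!\,(13M)^lM^{j-l}\le e^{1/13}B^d\,j!\,(13M)^j.\qedhere
\]
\end{proof}

The following lemma is the only place where Lemma~\ref{class} is used.

\begin{lemma}\label{indep}
Let $\Gamma\subset Y$ be an irreducible curve over $\overline\Q$. Then there is an index $\nu$ such
that $s_{\nu,0},s_{\nu,1},s_{\nu,2},\ldots$ are linearly independent as functions on $\Gamma$.
\end{lemma}

\begin{proof}
If $\Gamma$ is a line parallel to the $\zeta$-axis we may take $\nu=0$. Otherwise the smooth
projective model $\widetilde\Gamma$ has a finite map to $\widetilde C$, of degree $n$, say. The
rational functions $\zeta_0=\zeta$, $\zeta_1=\zeta+g_0$ and $\zeta_2=\zeta-g_2$ on
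$\widetilde\Gamma$ satisfy $\zeta_{i+1}-\zeta_i=g_i$. If each $\zeta_i$ were regular above $C_i$,
then the functions $n^{-1}{\rm Tr}(\zeta_i)$ on $\widetilde C$ would also be regular above $C_i$,
and would have the same differences $g_i$. This contradicts Lemma~\ref{class}.

Hence some $\zeta_\nu$ has a pole at a point $Q\in\widetilde\Gamma$ lying above $C_\nu$. On
$\Gamma$ we have
\[
(x_0/x_\nu)^ds_{\nu,j}=x_\nu^{-d}S^{(\nu)}_{\nu,j}(\x,\zeta_\nu).
\]
The right side is a monic polynomial of degree $j$ in $\zeta_\nu$, with coefficients regular at
$Q$. These functions have distinct orders at $Q$, and so are linearly independent.
\end{proof}

\section{Setting Up the Determinant Method}

Both theorems are trivial if $N(B)\le d^2$, so we suppose that there are $d^2+1$ points of height
at most $B$. We first bound $h$, as in~\cite[Theorem~4]{ann}. By B\'ezout's theorem, a form of
degree $d$ vanishing at these points is a multiple of $F$. The coefficients of $F$ are therefore
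proportional to minors of order $O(d^2)$ of an integer matrix with entries of modulus at most
$B^d$. Since $F$ is primitive it follows that
\begin{equation}\label{hb}
h\ll L^3.
\end{equation}

Let $\cl{C}$ be the set of primitive integer zeros $\x$ of $F$ with $x_0>0$ and $\max|x_i|\le B$,
for which the integer
\[
\rho(\x)=x_0\frac{\partial F}{\partial x_2}(\x)
\]
is non-zero. B\'ezout's theorem gives $N(B)\le\#\cl{C}+d^2$. Let $\cl{A}\subset Y(\Q)$ consist of
the lifts of the elements of $\cl{C}$ provided by Lemma~\ref{lift}, so that
\begin{equation}\label{mult}
\#\cl{A}=M\,\#\cl{C}.
\end{equation}
If $\ba$ lifts $\x$ we write $\rho(\ba)=\rho(\x)$. For a square-free integer $q$, the points of
$\cl{A}$ with $\rho(\ba)$ coprime to $q$ can be reduced modulo $q$. A non-empty fibre of this
reduction map will be called a \emph{class modulo $q$}. We define classes in $\cl{C}$ in the same
way, by reducing $(x_1/x_0,x_2/x_0)$. Our aim is to show that, for large enough $q$, every class in
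$\cl{A}$ lies on a curve of degree $L^{O(1)}$, and then to count the points on these curves.

We now fix our parameters. Let $X=L^{c_1}$, and put
\begin{equation}\label{par}
\alpha=\max\Bigl\{1,\ \frac{\log B}{d}-\frac{h}{2d^2}+c_0\Bigr\},\qquad\eta=h+\log(26X),
\end{equation}
\[
k=\Bigl\lceil\frac{X}{d\alpha}\Bigr\rceil,\qquad m=\Bigl\lceil\frac{2X}{\eta}\Bigr\rceil,\qquad
E=d(k+dm).
\]
The absolute constant $c_0\ge1$ will be specified in the proof of Lemma~\ref{arch}, and $c_1$ is
then taken to be a sufficiently large absolute constant. By~(\ref{hb}) we may suppose that
\[
L^3,\ \alpha,\ \eta\le X^{1/10}.
\]
In particular $k\ge d$ and $X^{9/10}\le m\le2X$. The constants in error terms written as powers of
$X$ will not depend on $c_1$. Since $13mM\le e^\eta$, Lemma~\ref{lift} yields
\begin{equation}\label{size}
|x_0^ds_{\nu,j}(\ba)|\le2B^de^{j\eta}\qquad(\ba\in\cl{A},\ 0\le j<m).
\end{equation}

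The $p$-adic input is the usual one, from~\cite[\S3]{ann}.

\begin{lemma}\label{local}
Let $t=1$ or $2$. Suppose that $3-t$ polynomials in three variables over $\Z_p$ vanish at
$\ba\in\Z_p^3$, and that their gradients at $\ba$ are linearly independent modulo $p$. Let
$\ba_1,\ldots,\ba_n\in\Z_p^3$ be common zeros congruent to $\ba$ modulo $p$. Then for any
polynomials $\phi_1,\ldots,\phi_n$ over $\Z_p$ we have
\[
v_p\bigl(\det(\phi_j(\ba_l))_{j,l}\bigr)\ge
\begin{cases}
n(n-1)/2,&t=1,\\[2pt]
\frac{2\sqrt2}{3}n^{3/2}-2n,&t=2.
\end{cases}
\]
\end{lemma}

\begin{proof}
By the implicit function theorem we may write $\phi_j(\ba_l)=\Phi_j(\mathbf y_l)$, where $\Phi_j$ is
a power series over $\Z_p$ and $\mathbf y_l\in(p\Z_p)^t$ consists of $t$ fixed coordinates of
$\ba_l-\ba$. Expand the determinant by multilinearity in the $\Phi_j$. A term vanishes unless it
involves $n$ distinct monomials. The valuation is thus at least the sum of the $n$ smallest degrees
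of monomials in $t$ variables. The $j$-th smallest degree is $j-1$ if $t=1$, and is at least
$\sqrt{2j}-2$ if $t=2$.
\end{proof}

\section{Three Vanishing Determinants}

Since $F$ is primitive, the integer forms of degree $k$, taken modulo $F$, make up a free abelian
group $V$. Its rank is
\[
D=\binom{k+2}{2}-K=dk-\frac{d(d-3)}2,\qquad\mbox{where }K=\binom{k-d+2}{2}.
\]
In particular
\begin{equation}\label{D}
dk\ge D\ge\frac X\alpha\bigl(1-O(X^{-4/5})\bigr).
\end{equation}
Let $G_1,\ldots,G_D$ be forms representing a basis of $V$. Take $\mu=1$ or $\mu=m$, and put
$n=D\mu$. Given $n$ points of $\cl{A}$, let $\Delta_\mu$ be the $n\times n$ determinant in which the
row belonging to a point $\ba$, lifting $\x$, has entries
\[
G_l(\x)\,x_0^ds_{0,j}(\ba)\qquad(1\le l\le D,\ 0\le j<\mu).
\]
By Lemma~\ref{lift}, $\Delta_\mu$ is an integer.

\begin{lemma}\label{arch}
If $\Delta_\mu\ne0$ then
\[
\frac1n\log|\Delta_\mu|\le X+\frac{(\mu-1)\eta}{2}+O(X^{1/5}).
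\]
\end{lemma}

\begin{proof}
Choose integers $0\le b_1,b_2\le d$ so that $\lambda=f(b_1,b_2)$ has maximal modulus. Lagrange
interpolation in each variable shows that
\[
M\le(d+1)^2\bigl((d+1)!\bigr)^2|\lambda|,
\]
while $|\lambda|\le d^dM$. Thus $\lambda$ is a non-zero integer with
$\log|\lambda|=h+O(d\log d)$.

Use the coordinates $y_0=x_0$, $y_1=x_1-b_1x_0$ and $y_2=x_2-b_2x_0$, in which the coefficient of
$y_0^d$ in $F$ is $\lambda$. There are $D$ monomials of degree $k$ in the $y_i$ which are not
divisible by $y_0^d$. They span a subgroup of index $|\lambda|^K$ in $V$. Indeed the quotient is
generated by the $K$ monomials $y_0^dw$, with $w$ of degree $k-d$, subject to the relations coming
from the products $Fw$. When the $w$ are ordered by their degree in $y_0$, the matrix of these
relations is triangular, with diagonal entries $\lambda$.

Replacing the $G_l$ by these $D$ monomials therefore multiplies $\Delta_\mu$ by
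$\pm\lambda^{K\mu}$. We have $|y_i|\le(d+1)B$, so that~(\ref{size}) gives
\[
\frac1n\log|\Delta_\mu|\le\log(2nB^d)+\frac{(\mu-1)\eta}2+k\log\bigl((d+1)B\bigr)-\frac KD\log|\lambda|.
\]
Now $K\ge k^2/2-dk$ and $D\le dk$, whence $K/D\ge k/(2d)-1$. The last two terms together are thus
at most
\[
dk\Bigl(\frac{\log B}d-\frac h{2d^2}+c_0\Bigr)+O(L^3)
\]
for a suitable absolute constant $c_0\ge1$. This is the constant we use in~(\ref{par}). The lemma
follows, since $dk\alpha\le X+d\alpha$ and $n\ll X^2$.
\end{proof}

The case $\mu=1$ makes no use of the lifts. It recovers the estimate of Ellenberg and Venkatesh for
large coefficients.

\begin{lemma}\label{base}
If $q$ is square-free and $\log q\ge2\alpha+1$, then each class modulo $q$ in $\cl{C}$ has at most
$dk$ elements.
\end{lemma}

\begin{proof}
Form $\Delta_1$ from any $D$ elements of the class. Its entries are
\[
x_0^{k+d}G_l(1,x_1/x_0,x_2/x_0).
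\]
For each $p\mid q$ we apply Lemma~\ref{local} to the points $(x_1/x_0,x_2/x_0,0)$, which satisfy
$f=\zeta=0$. This shows that $q^{D(D-1)/2}$ divides $\Delta_1$. If $\Delta_1\ne0$ then
Lemma~\ref{arch} and~(\ref{D}) give
\[
\log q\le2\alpha\bigl(1+O(X^{-4/5})\bigr)<2\alpha+1.
\]
Hence all these determinants vanish, and some non-trivial linear combination of the $G_l$ is zero
on the whole class. B\'ezout's theorem completes the proof.
\end{proof}

\begin{lemma}\label{surface}
If $q$ is square-free and $\log q\ge\frac32\sqrt{\alpha\eta}+1$, then each class $S$ modulo $q$ in
$\cl{A}$ lies in a union $Z(S)\subset Y$ of irreducible curves over $\overline\Q$, of total degree
at most $E$.
\end{lemma}

\begin{proof}
Form $\Delta_m$ from any $n=Dm$ points of $S$. Each row is $x_0^{k+d}$ times the vector of values of
the integer polynomials $G_l(1,\xi_1,\xi_2)s_{0,j}$. By Lemma~\ref{local}, applied with the single
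equation $f=0$, and by~(\ref{D}), every $p\mid q$ satisfies
\[
\frac{v_p(\Delta_m)}n\ge\frac{2\sqrt2}3\sqrt{Dm}-2\ge
\frac{4X}{3\sqrt{\alpha\eta}}\bigl(1-O(X^{-4/5})\bigr).
\]
If $\Delta_m\ne0$ then $n^{-1}\log|\Delta_m|\le2X+O(X^{1/5})$ by Lemma~\ref{arch}, and so
\[
\log q\le\tfrac32\sqrt{\alpha\eta}\,\bigl(1+O(X^{-4/5})\bigr)<\tfrac32\sqrt{\alpha\eta}+1.
\]
Hence all the determinants vanish, and there is a non-trivial combination
\[
\Phi=\sum_{l,j}c_{l,j}\,G_l(1,\xi_1,\xi_2)\,s_{0,j}
\]
which is zero on $S$. Since $s_{0,j}$ is monic of degree $j$ in $\zeta$, the leading coefficient of
$\Phi$ with respect to $\zeta$ is not divisible by $f$. Thus $\Phi$ does not vanish identically on
the irreducible surface $Y$. It has degree at most $k+dm$, and we take $Z(S)$ to be its zero set
in $Y$.
\end{proof}

Our third determinant treats the points on one of these curves. It requires $q$ to avoid certain
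primes which depend on the curve.

\begin{lemma}\label{curve}
Let $\Gamma\subset Y$ be an irreducible curve over $\overline\Q$ of degree at most $E$. With at most
$E^2$ exceptions, each $\ba\in\Gamma\cap\cl{A}$ has an associated positive integer
$\rho(\Gamma,\ba)\le\exp(L^{O(1)})$ with the following property. If $q$ is square-free and coprime
to $\rho(\ba)\rho(\Gamma,\ba)$, and $\log q\ge\eta+1$, then the class of $\ba$ modulo $q$ contains
at most $E^2$ points of $\Gamma$.
\end{lemma}

\begin{proof}
If $\#(\Gamma\cap\cl{A})\le E^2$ we regard all these points as exceptions. Otherwise we take the
exceptions to be the singular points of $\Gamma$, of which there are at most $E^2$.

Fix $E^2+1$ points of $\Gamma\cap\cl{A}$. A polynomial of degree at most $E$ vanishes on $\Gamma$ if
and only if it vanishes at these points. Their coordinates have logarithmic height $L^{O(1)}$, by
Lemma~\ref{lift} and~(\ref{hb}). By Cramer's rule, the space of such polynomials therefore has a
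basis with integer coefficients of size $\exp(L^{O(1)})$.

Let $\ba\in\Gamma\cap\cl{A}$ be a non-singular point of $\Gamma$. A general parallel projection
maps $\Gamma$ to a plane curve of degree at most $E$ which is non-singular at the image of $\ba$.
Two such projections give polynomials in our space whose gradients at $\ba$ are independent. Hence
there is a member $\Psi$ of the basis such that $\nabla\Psi(\ba)$ and $\nabla f(\ba)$ are
independent. We let $\rho(\Gamma,\ba)$ be the modulus of the numerator of a non-zero $2\times2$
minor formed from these two vectors. This has the required size.

Now choose $\nu$ as in Lemma~\ref{indep}. For any $m$ points of $\Gamma$ in the class of $\ba$,
consider the integer determinant $\Delta$ whose rows are the values of $x_0^ds_{\nu,j}$, for
$0\le j<m$. Lemma~\ref{local}, applied with the equations $f=\Psi=0$, shows that $q^{m(m-1)/2}$
divides $\Delta$. On the other hand~(\ref{size}) gives
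\[
|\Delta|\le(2mB^d)^me^{\eta m(m-1)/2}.
\]
If $\Delta\ne0$ it follows that
\[
\log q\le\eta+\frac{2\log(2mB^d)}{m-1}<\eta+1.
\]
Thus $\Delta=0$, and the points in question all satisfy one non-trivial linear relation between
$s_{\nu,0},\ldots,s_{\nu,m-1}$. This relation has degree at most $dm\le E$, and by
Lemma~\ref{indep} it does not hold identically on $\Gamma$. It therefore has at most $E^2$
solutions on $\Gamma$.
\end{proof}

For exceptional points we put $\rho(\Gamma,\ba)=1$.

\section{Choosing the Moduli}\label{moduli}

We cannot apply Lemma~\ref{curve} directly to the components of $Z(S)$, since they may well be
singular modulo the very modulus used to construct them. Following Salberger, we change the modulus
one prime at a time.

\begin{prop}\label{main}
We have both
\begin{equation}\label{first}
N(B)\le L^{O(1)}e^{2\alpha}
\end{equation}
and
\begin{equation}\label{second}
N(B)\le L^{O(1)}\exp\bigl(\max\{3\sqrt{\alpha\eta}-\eta,\ \eta\}\bigr).
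\end{equation}
\end{prop}

\begin{proof}
We need two facts about reduction modulo $p$. Kaltofen~\cite[Theorem~7]{Ka} gives integer
polynomials in the coefficients of $F$, of degree and logarithmic height $d^{O(1)}$, which over any
field vanish simultaneously precisely when $F$ fails to be absolutely irreducible of degree $d$.
By~(\ref{hb}) there is thus a positive integer $\rho_0\le\exp(L^{O(1)})$ such that $F$ is absolutely
irreducible modulo every $p\nmid\rho_0$. For these primes Weil's bound, in its form for singular
curves~\cite{AP}, gives
\begin{equation}\label{weil}
\#C(\F_p)\le p+1+(d-1)(d-2)\sqrt p\le p\,(1+d^2p^{-1/2}).
\end{equation}

Take $\tau=2\alpha+1$ for the proof of~(\ref{first}), and
$\tau=\max\{\frac32\sqrt{\alpha\eta},\eta\}+1$ for the proof of~(\ref{second}). Let $W=L^{O(1)}$ be
a sufficiently large integer which exceeds $d$, $\tau$, and the number of prime factors of each of
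the integers $\rho_0$, $\rho(\ba)$ and $\rho(\Gamma,\ba)$. Divide $(W^6,2W^6]$ into $W$ equal
intervals. By Chebyshev's estimate one of them contains $\gg W^5/\log W$ primes. Hence there is a
number $P_0\in[W^6,2W^6]$, and a set $\cl{P}$ of at least $W^4$ primes not dividing $\rho_0$, such
that
\[
\cl{P}\subset[P_0,\,(1+W^{-1})P_0].
\]
Put $r=\lceil\tau/\log P_0\rceil\le W$. If $q$ is a product of $r$ or $r+1$ distinct primes from
$\cl{P}$ then
\[
e^\tau\le q\le L^{O(1)}e^\tau.
\]
Moreover $\prod_{p\mid q}(1+d^2p^{-1/2})\le(1+W^{-1})^{W+1}\ll1$. By~(\ref{weil}) there are
therefore $O(q)$ classes modulo $q$ in $\cl{C}$, and $O(q^2)$ classes modulo $q$ in $\cl{A}$.

Choose $p_1,\ldots,p_{2r}$ independently and uniformly at random from $\cl{P}$, and put
\[
q_j=p_{j+1}p_{j+2}\cdots p_{j+r}\qquad(0\le j\le r).
\]
For a given $\x\in\cl{C}$, the probability that two of the primes coincide, or that one of them
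divides $\rho(\x)$, is at most $(2r^2+2rW)W^{-4}\le4W^{-2}$. There is thus a choice of distinct
primes for which $q_0$ is coprime to $\rho(\x)$ for at least half of the elements of $\cl{C}$.
Lemma~\ref{base} then gives $\#\cl{C}\ll q_0dk$, which proves~(\ref{first}).

We turn to~(\ref{second}). Before choosing the primes, we fix a set $Z(S)$ as in
Lemma~\ref{surface} for every square-free $q\ge e^\tau$ and every class $S$ modulo $q$. For each
$\ba\in S$ we also fix a component $\Gamma(\ba;q)$ of $Z(S)$ containing $\ba$. We call
$\ba\in\cl{A}$ \emph{good} if the primes $p_1,\ldots,p_{2r}$ are distinct, none of them divides
$\rho(\ba)$, and $q_r$ is coprime to $\rho(\Gamma(\ba;q_0),\ba)$. The last integer depends only on
$\ba$ and $p_1,\ldots,p_r$, whereas $q_r=p_{r+1}\cdots p_{2r}$. Hence the probability that a given
point is not good is at most
\[
4W^{-2}+rW\cdot W^{-4}\le\tfrac12.
\]
We may therefore fix the primes so that at least half of the points of $\cl{A}$ are good. The good
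points are of two kinds.

Suppose first that $\Gamma(\ba;q_j)\ne\Gamma(\ba;q_{j+1})$ for some $j<r$. The class of $\ba$ modulo
$q_jp_{j+r+1}$ determines its classes $S$ and $S'$ modulo $q_j$ and $q_{j+1}$. The point $\ba$ lies
on a component of $Z(S)$ and on a different curve which is a component of $Z(S')$. By B\'ezout's
theorem there are at most $E^2$ such points. Summing over $j$ and over the classes, we obtain at
most $L^{O(1)}e^{2\tau}$ points of this kind.

For the remaining good points we have $\Gamma(\ba;q_r)=\Gamma(\ba;q_0)$, so that $q_r$ is coprime to
$\rho(\Gamma(\ba;q_r),\ba)$. Fix a class $S$ modulo $q_r$ and a component $\Gamma$ of $Z(S)$, and
consider the remaining good points $\ba\in S$ with $\Gamma(\ba;q_r)=\Gamma$. Either all of them are
exceptions in Lemma~\ref{curve}, or the lemma applies to one of them and bounds
$\#(S\cap\Gamma)$. In both cases there are at most $E^2$. The total number of points of the second
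kind is thus $O(q_r^2E^3)$.

We conclude that $\#\cl{A}\le L^{O(1)}e^{2\tau}$. Since $M=e^\eta/(26X)$, the
bound~(\ref{second}) now follows from~(\ref{mult}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{one}]
Put
\[
\sigma=\frac{2d}{2d^2+1}\log B,\qquad\mbox{so that}\qquad\frac{\log B}d=\sigma+\frac\sigma{2d^2}.
\]
We must show that $N(B)\le L^{O(1)}e^{2\sigma}$. Since $\eta=h+O(\log L)$, the
definition~(\ref{par}) gives
\[
\alpha\le\sigma+\frac{\max\{\sigma-\eta,0\}}{2d^2}+O(\log L).
\]
If $\eta\ge\sigma$ the result follows from~(\ref{first}). If $\eta<\sigma$ we have
\[
3\sqrt{\alpha\eta}-\eta\le\frac{3\alpha+\eta}2\le
2\sigma-\Bigl(\frac12-\frac3{4d^2}\Bigr)(\sigma-\eta)+O(\log L),
\]
and the result follows from~(\ref{second}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{two}]
Let $y=\sqrt{\alpha\min\{\alpha,\eta\}}$. Using~(\ref{second}) if $\eta\le\alpha$,
and~(\ref{first}) otherwise, we have $N(B)\le L^{O(1)}e^{3y}$. Since
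$\alpha\le d^{-1}\log B+c_0$ and $\min\{\alpha,\eta\}\le y$, we see that
$y^2\le d^{-1}\eta\log B+c_0y$. Thus
\[
y\le\sqrt{d^{-1}\eta\log B}+c_0.
\]
Finally, $\eta\le\log\|F\|+O(\log L)$.
\end{proof}

The corollary follows from Theorem~\ref{two} and the inequality $\sqrt{a+b}\le\sqrt a+\sqrt b$.

\section{Proof of Lemma~\ref{sections}}\label{BA}

We begin with two ways of splitting up Laurent polynomials with rational coefficients. Both work
monomial by monomial, and introduce no new monomials or denominators.

\smallskip\noindent
{\bf Splitting one.} {\it If $w$ is homogeneous of degree zero, then $w=w_0+w_1+w_2$ with
$w_i\in\Q R_{i,i+1}$ and $|w_i|_1\le|w|_1$.} This holds because a monomial of degree zero has at
least one non-negative exponent.

\smallskip\noindent
{\bf Splitting two.} {\it If $t_i\in\Q R_{i,i+1}$ and $t_0+t_1+t_2=0$, then
$t_i=\psi_i-\psi_{i+1}$, with $\psi_i\in\Q R_i$ and $|\psi_i|_1\le|t_0|_1+|t_1|_1+|t_2|_1$.} We may
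suppose that the $t_i$ are multiples of a single monomial. If it has two or more negative
exponents then at most one $t_i$ is non-zero, so all of them vanish. Otherwise we may assume, after
a cyclic permutation, that the exponents of $x_1$ and $x_2$ are non-negative. We then take
$(\psi_0,\psi_1,\psi_2)=(t_0,0,-t_1)$, noting that $t_1=0$ if the exponent of $x_0$ is negative.

\smallskip
Now fix $\nu$, and write $\gamma=g_0+g_1+g_2$. We shall construct power series
$\varphi_i\in(\Q R_i)[[T]]$ and $w_i\in(\Q R_{i,i+1})[[T]]$ for which the four series
\begin{align*}
\cl{E}_i&=\varphi_i-e^{Tg_i}\varphi_{i+1}-Fw_i\qquad(i=0,1,2),\\
\cl{E}_*&=w_0+e^{Tg_0}w_1+e^{T(g_0+g_1)}w_2+\varphi_0\,\frac{e^{T\gamma}-1}{F}
\end{align*}
all vanish. Here
\[
\frac{e^{T\gamma}-1}F=\frac1{u_0u_1u_2}\sum_{n\ge1}\frac{\gamma^{n-1}T^n}{n!}
\]
by~(\ref{gamma}). For any series $\varphi_i$ and $w_i$ whatever, we have the identity
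\begin{equation}\label{ident}
\cl{E}_0+e^{Tg_0}\cl{E}_1+e^{T(g_0+g_1)}\cl{E}_2=-F\cl{E}_*.
\end{equation}

We require the coefficients $\varphi_{i,l}$ and $w_{i,l}$ of $T^l$ to have the following
properties.
\begin{enumerate}
\item[(a)] They are homogeneous of degrees $d$ and $0$ respectively, and they have integer
coefficients after multiplication by $l!$.
\item[(b)] All exponents occurring in them are at least $-dl$.
\item[(c)] We have $|\varphi_{i,l}|_1\le(13M)^l$ and $M|w_{i,l}|_1\le(13M)^l$.
\end{enumerate}
We start with $\varphi_{i,0}=x_\nu^d$ and $w_{i,0}=0$. Suppose that $j\ge1$, and that the
coefficients with $l<j$ have been chosen so that the four series vanish modulo $T^j$. For the moment
take all later coefficients to be zero. Put
\[
\Sigma=\sum_{l<j}(13M)^l\frac{M^{j-l}}{(j-l)!}\le(e^{1/13}-1)(13M)^j\le\frac{(13M)^j}{12}.
\]
By~(\ref{split}), each of $|g_i|_1$, $|g_0+g_1|_1$ and $|\gamma|_1$ is at most $M$. The coefficient
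of $T^j$ in $\cl{E}_*$ is therefore homogeneous of degree zero, with norm at most $3\Sigma/M$. We
apply the first splitting to its negative, and so obtain $w_{i,j}$ with
$M|w_{i,j}|_1\le3\Sigma$, for which $\cl{E}_*$ vanishes modulo $T^{j+1}$.

With these terms included, let $-t_i\in\Q R_{i,i+1}$ be the coefficient of $T^j$ in $\cl{E}_i$. Then
$|t_i|_1\le4\Sigma$, and~(\ref{ident}) shows that $t_0+t_1+t_2=0$. The second splitting produces
$\varphi_{i,j}\in\Q R_i$ with $|\varphi_{i,j}|_1\le12\Sigma$, for which each $\cl{E}_i$ vanishes
modulo $T^{j+1}$. This does not alter $\cl{E}_*$ modulo $T^{j+1}$, since $(e^{T\gamma}-1)/F$ has no
constant term.

We have now verified (c) for $l=j$. The fixed series $e^{Tg_i}$, $e^{T(g_0+g_1)}$ and
$(e^{T\gamma}-1)/F$ satisfy the conditions on denominators and exponents in (a) and (b). These
conditions are preserved by sums, by products and by the two splittings, and the degrees are as
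stated. Hence (a) and (b) hold for $l=j$ too, and the induction is complete.

Finally we put $\varphi^{(i)}_{\nu,l}=l!\,\varphi_{i,l}$. Parts (i) and (ii) of the lemma are then
immediate. For part (iii) we observe that
\[
\sum_{j\ge0}S^{(i)}_{\nu,j}(\x,Z)\frac{T^j}{j!}=\varphi_i\,e^{TZ},
\]
and that $\cl{E}_i=0$ gives
\[
\varphi_i\,e^{TZ}-\varphi_{i+1}\,e^{T(Z+g_i)}=Fw_i\,e^{TZ}.
\]
Comparing the coefficients of $T^j/j!$ completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{Al} L. Alp\"oge, Announcement of a proof of an effective form of Vojta's conjecture,
7 December 2026 (as cited in arXiv:2612.40668).

\bibitem{As} V. Asiryan, An explicit conditional height bound for perfect cuboids,
arXiv:2612.17510.

\bibitem{AP} Y. Aubry and M. Perret, A Weil theorem for singular curves, in {\it Arithmetic,
geometry and coding theory (Luminy, 1993)}, de Gruyter, 1996, 1--7.

\bibitem{six} M. Bhargava, A. Shankar, T. Taniguchi, F. Thorne, J. Tsimerman and Y. Zhao, Bounds on
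2-torsion in class groups of number fields and integral points on elliptic curves,
{\it J. Amer. Math. Soc.} 33 (2020), 1087--1099.

\bibitem{BCN} G. Binyamini, R. Cluckers and D. Novikov, Bounds for rational points on algebraic
curves, optimal in the degree, and dimension growth, arXiv:2302.04209.

\bibitem{BP} E. Bombieri and J. Pila, The number of integral points on arcs and ovals,
{\it Duke Math. J.} 59 (1989), 337--357.

\bibitem{CHM} L. Caporaso, J. Harris and B. Mazur, Uniformity of rational points,
{\it J. Amer. Math. Soc.} 10 (1997), 1--35.

\bibitem{CCDN} W. Castryck, R. Cluckers, P. Dittmann and K.H. Nguyen, The dimension growth
conjecture, polynomial in the degree and without logarithmic factors, {\it Algebra Number Theory}
14 (2020), 2261--2294.

\bibitem{EV} J. Ellenberg and A. Venkatesh, On uniform bounds for rational points on nonrational
curves, {\it Int. Math. Res. Not.} 2005, no.~35, 2163--2181.

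\bibitem{Ha} R. Hartshorne, {\it Algebraic geometry}, Springer, 1977.

\bibitem{ann} D.R. Heath-Brown, The density of rational points on curves and surfaces,
{\it Ann. of Math.} 155 (2002), 553--595.

\bibitem{HBT} D.R. Heath-Brown and D. Testa, Counting rational points on cubic curves,
{\it Sci. China Math.} 53 (2010), 2259--2268; arXiv:0909.4246.

\bibitem{HV} H.A. Helfgott and A. Venkatesh, Integral points on elliptic curves and 3-torsion in
class groups, {\it J. Amer. Math. Soc.} 19 (2006), 527--550.

\bibitem{Ka} E. Kaltofen, Effective Noether irreducibility forms and applications,
{\it J. Comput. System Sci.} 50 (1995), 274--295.

\bibitem{Kr} I.M. Krichever, Methods of algebraic geometry in the theory of non-linear equations,
{\it Russian Math. Surveys} 32 (1977), no.~6, 185--213.

\bibitem{Sa} P. Salberger, Counting rational points on projective varieties,
{\it Proc. London Math. Soc.} 126 (2023), 1092--1133.

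\bibitem{Tr} M.H. Tran, Counting rational points on smooth cubic curves, {\it J. Number Theory}
189 (2018), 138--146.

\bibitem{Wa} M.N. Walsh, Bounded rational points on curves, {\it Int. Math. Res. Not.} 2015,
no.~14, 5644--5658.

\end{thebibliography}
\end{document}
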